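\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Var{\mathrm{Var}\,}
\def\eps{\varepsilon}

\begin{document}

\title{Random groups near density one half\\ do not act on low-dimensional CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that at densities $d>\frac12-ck^{-25}$, where $c>0$ is an absolute constant, a random group and all its subgroups of finite index fix a point whenever they act on a complete CAT(0) space of dimension at most $k$. In particular, the CAT(0) dimension of hyperbolic groups of geometric dimension two is unbounded, even up to commensurability.
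\end{abstract}

\section{Introduction}

The random groups in this paper are those of Gromov's density model.

\begin{defin}[cf. {\cite[Section 9.B]{gromov93}}, \cite{ollivier05}]
Fix $n\geq 2$ and $d\in(0,1)$. Write $F_n$ for the free group on $S=\{a_1,\ldots,a_n\}$ and $R_L$ for the set of its reduced words of length $L$. Let $R$ be a list of $\lfloor(2n-1)^{dL}\rfloor$ independent uniform samples from $R_L$. We call $R$ a \emph{random set of relators} and $G=\langle S|R\rangle$ a \emph{random group at density $d$}. An event holds \emph{with overwhelming probability} (w.o.p.) if its probability goes to $1$ as $L\to\infty$, with $n$ and $d$ fixed.
\end{defin}

The model is interesting below density $\frac12$.

\begin{thm}[\cite{gromov93}, \cite{ollivier04}; see {\cite[Theorem 11]{ollivier05}}]\label{phase}
If $d>\frac12$, then w.o.p.\ $G$ has at most two elements. If $d<\frac12$, then w.o.p.\ $G$ is infinite, hyperbolic, torsion-free and of geometric dimension $2$.
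\end{thm}

For $d<\frac1{12}$ the two-dimensional classifying space can be chosen negatively curved \cite{brown}. We ask whether random groups act on CAT(0) spaces of dimension two, or of any bounded dimension, at all densities below $\frac12$. This is a case of the general problem of whether the CAT(0) dimension of a hyperbolic group is bounded in terms of its geometric dimension. Brady and Crisp \cite{bc} showed that the two dimensions need not be equal.

\begin{defin}
The \emph{dimension} of a CAT(0) space is the supremum of the topological dimensions of its compact subsets (cf. \cite{kleiner}). A group has \emph{property $\mathrm F_k$} if each of its isometric actions on a non-empty complete CAT(0) space of dimension at most $k$ has a global fixed point.
\end{defin}

The spaces need not be locally compact or polyhedral, and the actions need not be semisimple. We prove the following.

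\begin{thm}\label{main}
There is an absolute constant $c>0$ such that for all $n\geq2$, $k\geq1$ and $d>\frac12-ck^{-25}$, w.o.p.\ every subgroup of finite index in a random group at density $d$ has property $\mathrm F_k$.
\end{thm}

Together with Theorem \ref{phase}, this answers both questions negatively.

\begin{cor}
For every $k$ there is a torsion-free hyperbolic group of geometric dimension $2$ all of whose subgroups of finite index have property $\mathrm F_k$. Moreover, at density $d<\frac12$, w.o.p.\ every complete CAT(0) space on which a finite index subgroup of $G$ acts properly has dimension at least $\left(2c/(1-2d)\right)^{1/25}$.
\end{cor}

We make no attempt to optimise the exponent. The theorem does not decide whether random groups act geometrically on CAT(0) spaces of large dimension.

Random groups fix points on simplicial trees at every density \cite{dgp}, and the same is true for CAT(0) cube complexes of fixed dimension \cite{munro}. The cubical dimension of small cancellation groups is unbounded \cite{jankiewicz}. The fixed point theorems for random groups on more general CAT(0) spaces, such as \cite{gromov03}, \cite{in}, \cite{ikn} and \cite{ns}, restrict the singularities of the space through a Poincar\'e inequality or the Izeki--Nayatani invariant. A bound on the dimension gives no such restriction, as the two-dimensional examples of Kondo \cite{kondo} show. To our knowledge, already property $\mathrm F_2$ was open for random groups.

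Outside the density model, hyperbolic groups with property $\mathrm F_k$ are constructed in \cite{abjlms}. There the fixed points come from torsion, and the argument does not pass to subgroups of finite index. Izeki \cite{izeki} treats arbitrary finite-dimensional CAT(0) spaces, for actions with vanishing rate of escape.

Our starting point is Orlef's proof that random groups are not left-orderable \cite{orlef}, which builds on the automata of \cite{dgp}. An order singles out a large language of words that cannot be relators. The language is described by so little data that $R$ meets all such languages at once. We replace the signs given by an order with distances. A word cannot be a relator if the quadrilateral formed by its four quarters violates the CAT(0) inequality. After a smoothing step, the sides and diagonals of this quadrilateral can be read from subwords shorter than $dL$, which is again little enough data for a union bound.

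It follows that almost every word satisfies the quadrilateral inequality. If passing to barycentres does not lower the energy of the action, then it does so almost with equality. This forces typical points of an orbit to form a large, almost regular Euclidean simplex, for which there is no room in dimension $k$. So the energy can be lowered indefinitely, and we converge to a fixed point.

Comparing energies of random walks of different lengths goes back to \cite{gromov03} (see also \cite{ikn}). Our smoothing is a variant of the barycentre argument for metric Markov cotype in \cite{mn}. Relators are also cut into four pieces in Oppenheim's work on the threshold for property (T) \cite{oppenheim}.

Section 2 collects what we need about CAT(0) spaces. In Section 3 we introduce block languages and reduce Theorem \ref{main} to a deterministic statement. Sections 4 and 5 deal with smoothing and with quadrilaterals, and Section 6 completes the proof. The union bound is carried out in Appendix A. Throughout, $C$ denotes a positive absolute constant, which may change from line to line.

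\section{CAT(0) spaces}

Let $(Y,\rho)$ be a complete CAT(0) space. All random points of $Y$ will take finitely many values. The following facts are standard.

\begin{lem}[cf. {\cite[Sections 2 and 4]{sturm}}]\label{cat}
\begin{itemize}
\item[(a)] If $b$ divides the geodesic from $p_0$ to $p_1$ in the ratio $t:(1-t)$, then for every $p\in Y$
\[\rho^2(p,b)\leq(1-t)\rho^2(p,p_0)+t\rho^2(p,p_1)-t(1-t)\rho^2(p_0,p_1).\]
\item[(b)] For points $p_0,\ldots,p_3$ and $\rho_{ab}=\rho(p_a,p_b)$,
\[\rho_{01}^2+\rho_{12}^2+\rho_{23}^2+\rho_{30}^2-\rho_{02}^2-\rho_{13}^2\geq(\rho_{01}-\rho_{23})^2.\]
\item[(c)] For a random point $U$, the function $p\mapsto\E\rho^2(p,U)$ attains its minimum $\Var U$ at a unique point $b$, the \emph{barycentre} of $U$. For every $p\in Y$ we have $\E\rho^2(p,U)\geq\rho^2(p,b)+\Var U$.
\end{itemize}
\end{lem}

The dimension enters only through Jung's inequality.

\begin{thm}[{\cite[Theorem 1.3]{cl}}]\label{jung}
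If $Y$ has dimension at most $k$, then every bounded subset of $Y$ satisfies $\mathrm{rad}^2\leq\frac{k}{2k+2}\,\mathrm{diam}^2$, where $\mathrm{rad}$ is its circumradius.
\end{thm}

We need an averaged version, which we obtain from Sturm's inductive means \cite{sturm}.

\begin{lem}\label{avjung}
Suppose $Y$ has dimension at most $k$. Let $U,U'$ be independent random points with the same law, and put $D=\rho^2(U,U')$. Then
\[\Var U\leq\left(\frac12-\frac1{8k}\right)\E D+Ck^{17/8}\,\E|D-\E D|.\]
\end{lem}

\begin{proof}
Choose $m\leq Ck^{17/16}$ such that $\lambda=\frac1m\sum_{i=1}^m\frac1i$ is at most $\frac1{2k+2}$. Let $U_1,\ldots,U_m$ be independent copies of $U$. Put $b_1=U_1$, and let $b_i$ be the point $\frac1i$ of the way from $b_{i-1}$ to $U_i$. By Lemma \ref{cat}(a), for every $p$,
\[i\rho^2(p,b_i)\leq(i-1)\rho^2(p,b_{i-1})+\rho^2(p,U_i)-\left(1-\tfrac1i\right)\rho^2(b_{i-1},U_i).\]
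Summing over $i\geq2$ gives
\[\sum_{i=1}^m\rho^2(p,U_i)\geq\sum_{i=2}^m\left(1-\tfrac1i\right)\rho^2(b_{i-1},U_i).\]
Since $U_i$ is independent of $b_{i-1}$, we have $\E\rho^2(b_{i-1},U_i)\geq\Var U$. So the set $\{U_1,\ldots,U_m\}$ satisfies $\E\,\mathrm{rad}^2\geq(1-\lambda)\Var U$. It also satisfies
\[\E\,\mathrm{diam}^2\leq\E D+\sum_{i<j}\E\left|\rho^2(U_i,U_j)-\E D\right|\leq\E D+m^2\,\E|D-\E D|.\]
It remains to apply Theorem \ref{jung} and to note that $\frac{k}{(2k+2)(1-\lambda)}=\frac{1}{2}\cdot\frac{1-1/(k+1)}{1-\lambda}\leq\frac12-\frac1{4k+4}$.
\end{proof}

\section{Balanced sets of relators}

For a word $y$ we write $y[i,j]$ for the subword formed by its letters with numbers $i+1,\ldots,j$. The following languages play the part of the languages of b-automata in \cite{dgp} and \cite{orlef}, with long blocks in place of letters.

\begin{defin}
An \emph{$h$-frame} is a choice of integers $0\leq b_0\leq b_1<b_2\leq b_3\leq L$ with $b_2-b_0\leq h$ and $b_3-b_1\leq h$. It cuts out of each $y\in R_L$ three \emph{blocks}
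\[u=y[b_0,b_1],\qquad s=y[b_1,b_2],\qquad u'=y[b_2,b_3].\]
An $h$-frame, a word $s_0$ and two sets of words $A,B$ define an \emph{$h$-block language}. It consists of all $y\in R_L$ such that $s=s_0$ and exactly one of the conditions $u\in A$, $u'\in B$ holds.
\end{defin}

From now on, $w$ is a uniformly random element of $R_L$. Given a list $R$ of elements of $R_L$, we denote by $r$ a uniformly random entry of $R$.

\begin{defin}
The list $R$ is \emph{$h$-balanced} if every $h$-block language $\mathcal L$ satisfies
\[|\P(r\in\mathcal L)-\P(w\in\mathcal L)|\leq\tfrac1L\,\P(w\in\mathcal L).\]
\end{defin}

The next proposition is proved in Appendix \ref{app}.

\begin{prop}\label{balanced}
If $0<d'<d$, then w.o.p.\ a random set of relators at density $d$ is $h$-balanced for all $h\leq d'L$.
\end{prop}

We use it in the following form.

\begin{lem}\label{transfer}
Let $R$ be $h$-balanced. In each of the following cases, the ratio of the expectations for $y=r$ and for $y=w$ lies between $1-\frac1L$ and $1+\frac1L$, or both expectations vanish:
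\begin{itemize}
\item[(a)] $|\varphi(u,s)-\psi(s,u')|$, where $u,s,u'$ are the blocks of $y$ in an $h$-frame and $\varphi,\psi$ are arbitrary real functions;
\item[(b)] any non-negative function of $y[i,j]$, where $j-i\leq h$.
\end{itemize}
\end{lem}

\begin{proof}
The number $|\varphi-\psi|$ is the measure of the set of $t\in\mathbb R$ for which exactly one of $\varphi>t$, $\psi>t$ holds. For fixed $t$ and $s$ this condition defines an $h$-block language. Summing over $s$ and integrating over $t$ gives (a). Part (b) is trivial if $i=j$. Otherwise it is the case of (a) with $u,u'$ empty and $\psi=0$.
\end{proof}

Theorem \ref{main} now reduces to a statement about a single presentation.

\begin{prop}\label{determ}
There is an absolute constant $c>0$ with the following property. Let $\eps=ck^{-25}$, let $L$ be large enough in terms of $n$ and $k$, and put $h=\lfloor L/2\rfloor-\lfloor\eps L\rfloor+2$. If $R$ is $h$-balanced, then every subgroup of finite index in $G=\langle S|R\rangle$ has property $\mathrm F_k$.
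\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $d'$ with $\frac12-\eps<d'<d$. For large $L$ we have $h\leq d'L$, so Propositions \ref{balanced} and \ref{determ} apply.
\end{proof}

\section{Smoothing equivariant maps}

Until the end of Section 6 we work in the setting of Proposition \ref{determ}, with $\eps<10^{-3}$ to be chosen in Section 6. We assume that $L$ is large in terms of $n$ and $\eps$ only. A subgroup $H\leq G$ of finite index acts on a complete CAT(0) space $(Y,\rho)$ of dimension at most $k$.

By a \emph{map} we mean a function $f\colon G\to Y$ with $f(ax)=af(x)$ for all $a\in H$. Maps exist, since the values on coset representatives can be chosen freely. A constant map is the same as a fixed point of $H$. We identify words with their images in $G$.

Let $x$ be uniformly distributed on a set of representatives of $H\backslash G$, independently of all other random choices. We write $\|\cdot\|$ for the $L^2$ norm of a random variable.

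\begin{rem}\label{shift}
Distances such as $\rho(f(xa),g(xb))$ depend on $x$ only through $Hx$. If $a$ is determined by the other random choices, then the coset $Hxa$ is uniform and independent of these choices. We may therefore move the base point from $x$ to $xa$ in any expectation.
\end{rem}

Let $(W_t)_{t\geq0}$ be the lazy simple random walk on $F_n$. At each step it stays put with probability $\frac12$, and otherwise is multiplied on the right by a uniformly chosen letter. Its speed is $v=\frac{n-1}{2n}\in[\frac14,\frac12)$. We put
\[q=\lfloor L/(4v)\rfloor,\qquad \ell=\lfloor\eps L\rfloor.\]
Thus $\frac L2-1\leq q\leq L$, and $W_q$ typically has length about $\frac L4$.

\begin{defin}
For maps $f,g$ let
\[E_t(f,g)=\E\rho^2(f(x),g(xW_t)),\qquad F(f)=E_{2q}(f,f).\]
Let $S_i(f)=\E\rho^2(f(x),f(xe))$, where $e$ is a uniformly random reduced word of length $i$, and let $\sigma(f)=\max_{i\leq\ell}S_i(f)$. We call $F(f)$ the \emph{energy} and $\sigma(f)$ the \emph{roughness} of $f$.
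\end{defin}

The walk is symmetric, so $E_t(f,g)=E_t(g,f)$. Call a random word \emph{radial} if, given its length, it is a uniform reduced word. For example, each $W_t$ is radial.

\begin{rem}\label{short}
If $e$ is radial and has length at most $\ell$, then $\|\rho(f(x),f(xe))\|\leq\sqrt{\sigma(f)}$. For any fixed word $e$, the triangle inequality gives $\|\rho(f(x),f(xe))\|\leq|e|\sqrt{2n\sigma(f)}$.
\end{rem}

Given a map $f$, define the map $f_t$ by letting $f_t(a)$ be the barycentre of $f(aW_t)$. Put $V_t=V_t(f)=E_t(f_t,f)$. This is the average over $x$ of the variance of $f(xW_t)$.

\begin{lem}\label{variance}
For all $i,j\geq0$ we have
\begin{equation}\label{inc}
V_{j+i}\geq V_j+E_i(f_{j+i},f_j).
\end{equation}
In particular, $V_j$ is non-decreasing in $j$. For $0\leq j\leq2q$ we have
\begin{equation}\label{split}
F(f)\geq E_j(f,f_j)+E_{2q-j}(f,f_j).
\end{equation}
\end{lem}

\begin{proof}
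Conditioning on the first $i$ steps of the walk and applying Lemma \ref{cat}(c), we get $E_{i+j}(g,f)\geq E_i(g,f_j)+V_j$ for every map $g$. Take $g=f_{j+i}$ for \eqref{inc}. Take $g=f$ and $i=2q-j$ for \eqref{split}.
\end{proof}

The map $f_j$ has small roughness whenever the variance grows slowly after time $j$.

\begin{lem}\label{smooth}
For every $j\geq0$ we have $\sigma(f_j)\leq72\,(V_{j+2\ell}-V_j)$.
\end{lem}

\begin{proof}
Put $\delta=V_{j+2\ell}-V_j$ and $S_i=S_i(f_j)$. For $i\leq2\ell$, run two independent walks of $i$ steps from $x$. Comparing the values of $f_j$ at their endpoints with $f_{j+i}(x)$ and using \eqref{inc}, we obtain
\[E_{2i}(f_j,f_j)\leq4E_i(f_{j+i},f_j)\leq4\delta.\]
The word $W_2$ has length $1$ with probability $\frac12$, so $S_1\leq8\delta$. The word $W_{4\ell}$ has length at least $\ell/2$ with probability at least $\frac12$, because $4v\geq1$ and $\ell$ is large. So $S_m\leq8\delta$ for some $m\geq\ell/2$.

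Let $i\leq\ell$ be even. Choose uniformly a pair $(e,e')$ of reduced words of length $m$ whose longest common prefix has length $m-i/2$. Then $e$, $e'$ and $e^{-1}e'$ are uniform reduced words of lengths $m$, $m$ and $i$. Hence $\sqrt{S_i}\leq2\sqrt{S_m}$. For odd $i$ we use $\sqrt{S_i}\leq\sqrt{S_{i-1}}+\sqrt{S_1}$. In both cases $\sqrt{S_i}\leq3\sqrt{8\delta}$.
\end{proof}

\section{Quadrilaterals}

This section contains the only use of the relators.

\begin{prop}\label{quad}
Let $\eps\leq\tau\leq1$ and $0\leq j\leq2q$. Let $f,g$ be maps with $\sigma(f),\sigma(g)\leq\tau$ and
\[\mathcal E:=E_j(f,g)+E_{2q-j}(f,g)\leq1.\]
Put $\eta=2\mathcal E-F(f)-F(g)$. Then:
\begin{itemize}
\item[(a)] $\eta\geq-C\sqrt\tau$.
\item[(b)] If $j=q$, then $D=\rho^2(f(xW_q),f(xW_q'))$, where $W_q'$ is an independent copy of $W_q$, satisfies
\[\E\big|D-\E[D\mid x]\big|\leq C\left(|\eta|+\sqrt\tau\right)^{1/2}.\]
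\end{itemize}
\end{prop}

To prove it, we first compare the walk with a reduced word. Almost surely the walk converges to a uniformly random infinite reduced word. We take $w$ to be the prefix of length $L$ of that word.

\begin{lem}\label{coupling}
Let $0\leq t\leq4q$ and $0\leq i\leq L$ satisfy $|i-vt|\leq2$. Then every map $f$ satisfies
\[\E\rho^2\big(f(xW_t),f(xw[0,i])\big)\leq2\sigma(f).\]
\end{lem}

\begin{proof}
Put $e=W_t^{-1}w[0,i]$. The law of the walk is invariant under the automorphisms of the Cayley tree of $F_n$ fixing the identity. So, given the lengths of $W_t$, of $w[0,i]$ and of their longest common prefix, this pair of words is uniform. It follows that $e$ is radial.

The length of the walk is a birth-and-death chain with drift $v$ away from $0$. Hence, outside an event of probability exponentially small in $L$, we have $\big||W_t|-vt\big|\leq\ell/10$, and after time $t$ the length never drops below $|W_t|-\ell/10$. In that case $|e|\leq\ell$. We always have $|e|\leq5L$. By Remarks \ref{shift} and \ref{short}, the expectation is at most $\sigma(f)+50nL^2\,\P(|e|>\ell)\,\sigma(f)$, which is at most $2\sigma(f)$ for large $L$.
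\end{proof}

\begin{proof}[Proof of Proposition \ref{quad}]
Put $(t_0,\ldots,t_4)=(0,j,2q,2q+j,4q)$. Let $i_a=\lfloor vt_a\rfloor$ for $a\leq3$, and $i_4=L$. Let $f^0=f^2=f^4=f$ and $f^1=f^3=g$. For the walk and for a word $y\in R_L$, define
\[Z_a(W)=f^a(xW_{t_a}),\qquad Z_a(y)=f^a(xy[0,i_a]).\]
In both cases write $\rho_{ab}=\rho(Z_a,Z_b)$. We only consider the six pairs $ab$ that occur in
\[\Delta=\rho_{01}^2+\rho_{12}^2+\rho_{23}^2+\rho_{34}^2-\rho_{02}^2-\rho_{13}^2.\]
For these pairs $i_b-i_a\leq\lfloor L/2\rfloor+2=h+\ell$. We have $\E\Delta(W)=\eta$, and $\|\rho_{ab}(W)\|\leq2$ because $\mathcal E\leq1$. We will repeatedly use the inequality $\E|P^2-Q^2|\leq\|P-Q\|\,\|P+Q\|$.

\emph{From the walk to $w$.} By Lemma \ref{coupling},
\begin{equation}\label{Ww}
\|\rho_{ab}(W)-\rho_{ab}(w)\|\leq C\sqrt\tau.
\end{equation}

\emph{From $w$ to the relators.} Write $y[i_a,i_b]=y'e$, where $|y'|=\min(i_b-i_a,h)$, so that $|e|\leq\ell$. With $x_a=xy[0,i_a]$ we have
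\[\big|\rho_{ab}(y)-\rho(f^a(x_a),f^b(x_ay'))\big|\leq\rho(f^b(x_ay'),f^b(x_ay'e)).\]
By Remark \ref{shift}, the square of $\rho(f^a(x_a),f^b(x_ay'))$, averaged over $x$, is a function of $y'$ alone. Likewise the square of the right-hand side, averaged over $x$, is a function of $e$ alone. Lemma \ref{transfer}(b) applies to both. In particular, the right-hand side has norm at most $\sqrt{2\tau}$ for $y=w$ and for $y=r$. Since $\frac1L\leq\sqrt\tau$, we get
\[\big|\,\|\rho_{ab}(r)\|-\|\rho_{ab}(w)\|\,\big|\leq C\sqrt\tau.\]
So all these norms are at most $C$, and
\begin{equation}\label{mean}
|\E\Delta(r)-\eta|\leq C\sqrt\tau.
\end{equation}

\emph{Proof of (a).} The word $r$ is trivial in $G$, so $Z_4(r)=Z_0(r)$. Lemma \ref{cat}(b), applied to both pairs of opposite sides, gives
\begin{equation}\label{closed}
\Delta(r)\geq(\rho_{01}(r)-\rho_{23}(r))^2,\qquad\Delta(r)\geq(\rho_{12}(r)-\rho_{34}(r))^2.
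\end{equation}
In particular $\Delta(r)\geq0$, and (a) follows from \eqref{mean}.

\emph{Proof of (b).} Let $j=q$, and put $\theta=(|\eta|+\sqrt\tau)^{1/2}$. Note that $\sqrt\tau\leq\theta\leq C$. Consider
\[\Delta'=\rho_{02}^2+\rho_{13}^2-2\rho_{12}^2-2\rho_{23}^2=-\Delta+(\rho_{01}^2-\rho_{23}^2)+(\rho_{34}^2-\rho_{12}^2).\]
By \eqref{mean} and \eqref{closed}, $\E|\Delta'(r)|\leq C\theta$.

Let $\Delta''(y)$ be obtained from $\Delta'(y)$ by replacing $Z_0$ with $f(xy[0,\ell])$ and $Z_3$ with $g(xy[0,i_3-\ell])$. For $y=w$ and for $y=r$, both points move by at most $\sqrt{2\tau}$ in norm, by Lemma \ref{transfer}(b). Hence $\E|\Delta'(y)-\Delta''(y)|\leq C\sqrt\tau$ in both cases.

The numbers $\ell,i_1,i_2,i_3-\ell$ form an $h$-frame. Let $u,s,u'$ be the blocks of $y$, and put $z=xy[0,i_1]$. Then $\Delta''(y)=\varphi-\psi$, where
\begin{align*}
\varphi&=\rho^2(f(zu^{-1}),f(zs)),\\
\psi&=2\rho^2(g(z),f(zs))+2\rho^2(f(zs),g(zsu'))-\rho^2(g(z),g(zsu')).
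\end{align*}
The coset $Hz$ is uniform and independent of $y$. For each fixed coset, $\varphi$ depends only on $(u,s)$ and $\psi$ depends only on $(s,u')$. So Lemma \ref{transfer}(a) gives $\E|\Delta''(w)|\leq2\,\E|\Delta''(r)|\leq C\theta$. Using \eqref{Ww}, we conclude that
\[\E|\Delta'(W)|\leq C\theta.\]

Write $W_q=s_1$, $W_{2q}=s_1s_2$ and $W_{3q}=s_1s_2s_3$, and now let $z=xs_1$. Given $Hz$, the words $s_1^{-1},s_2,s_3$ are independent copies of $W_q$. We can thus identify $D$ with
\[\rho_{02}^2(W)=\rho^2(f(zs_1^{-1}),f(zs_2)),\]
with $z$ in the role of $x$. The other terms of $\Delta'(W)$ depend only on $Hz$, $s_2$ and $s_3$. Subtracting from $\Delta'(W)$ its conditional expectation given these three, we obtain
\[\E\big|D-\E[D\mid Hz,s_2]\big|\leq C\theta.\]
By symmetry, $\E\big|D-\E[D\mid Hz,s_1]\big|\leq C\theta$. Taking the conditional expectation given $(Hz,s_2)$ inside the last absolute value yields
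\[\E\big|\E[D\mid Hz,s_2]-\E[D\mid Hz]\big|\leq C\theta.\]
The sum of the last two displayed inequalities gives (b).
\end{proof}

\section{Decreasing the energy}

For $\Phi>0$, call a map $f$ \emph{$\Phi$-good} if $F(f)\leq\Phi$ and $\sigma(f)\leq300\eps\Phi$. Rescaling the metric of $Y$ turns a $\Phi$-good map into a $1$-good one.

Let $f$ be $1$-good. By \eqref{split} we have $2V_q\leq F(f)\leq1$. The triangle inequality and Remark \ref{short} give
\[V_{q+2\ell}\leq E_{q+2\ell}(f_q,f)\leq\left(\sqrt{V_q}+2\sqrt{\sigma(f)}\right)^2\leq V_q+C\sqrt\eps.\]
By Lemma \ref{smooth}, there is thus an absolute constant $C_1\geq300$ such that
\begin{equation}\label{tau}
\sigma(f_q)\leq\tau:=C_1\sqrt\eps.
\end{equation}

We now fix the parameters. Let $\gamma=c_1k^{-25/4}$, where $c_1\in(0,1)$ is a small absolute constant determined in the proof of Lemma \ref{gain}. Let $\eps=c_2\gamma^4=ck^{-25}$. Here the absolute constant $c_2$ is so small that $\eps<10^{-3}$, that $\sqrt\tau\leq\gamma$, and that the error term $C\sqrt\tau$ in Proposition \ref{quad}(a) is at most $\gamma/2$.

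The first step lowers the energy, at some cost in roughness.

\begin{lem}\label{gain}
If $f$ is $1$-good, then $F(f_q)\leq1-\gamma$.
\end{lem}

\begin{proof}
Suppose that $F(f_q)>1-\gamma$. By \eqref{tau}, Proposition \ref{quad} applies to $f$ and $g=f_q$ with $j=q$ and $\mathcal E=2V_q\leq F(f)\leq1$. We get
\[-\gamma\leq\eta=4V_q-F(f)-F(f_q)\leq F(f)-F(f_q)<\gamma.\]
The first inequality gives $4V_q\geq2V_q+1-2\gamma$, that is, $V_q\geq\frac12-\gamma$. Since $|\eta|\leq\gamma$, Proposition \ref{quad}(b) gives $\E\big|D-\E[D\mid x]\big|\leq C\sqrt\gamma$.

Apply Lemma \ref{avjung} to $U=f(xW_q)$ for each fixed $x$, and average over $x$. As $\E D=F(f)\leq1$, we obtain
\[\frac12-\gamma\leq V_q\leq\frac12-\frac1{8k}+Ck^{17/8}\sqrt\gamma=\frac12-\frac1{8k}+\frac{C\sqrt{c_1}}{k}.\]
This is a contradiction if $c_1$ is small enough.
\end{proof}

The second step restores the bound on roughness and keeps half of the gain.

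\begin{lem}\label{restore}
If $F(g)\leq1-\gamma$ and $\sigma(g)\leq\tau$, then $g_j$ is $(1-\gamma/2)$-good for some $j\leq2q$.
\end{lem}

\begin{proof}
The numbers $V_j(g)$ are non-negative and non-decreasing, and $V_{2q}(g)\leq F(g)$. The interval $[0,2q]$ contains at least $\frac1{4\eps}$ consecutive intervals of length $2\ell$. Hence $V_{j+2\ell}(g)-V_j(g)\leq4\eps F(g)$ for some $j\leq2q$. By Lemma \ref{smooth},
\[\sigma(g_j)\leq288\,\eps F(g)\leq300\,\eps(1-\gamma/2)\leq\tau.\]
By \eqref{split}, Proposition \ref{quad}(a) applies to $g$ and $g_j$ with $\mathcal E\leq F(g)$. It gives
\[F(g_j)\leq2\mathcal E-F(g)+\gamma/2\leq F(g)+\gamma/2\leq1-\gamma/2.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{determ}]
Since $H$ has finite index, maps form a complete metric space with the distance $\|\rho(f(x),g(x))\|$. For $j\leq2q$, Lemma \ref{cat}(c) and the triangle inequality give
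\[\|\rho(f(x),f_j(x))\|\leq\sqrt{E_j(f,f)}\leq2L\sqrt{\sigma(f)}.\]
Rescale the metric and apply \eqref{tau}, Lemma \ref{gain} and Lemma \ref{restore}. This shows that every $\Phi$-good map is within distance $CL\sqrt\Phi$ of a $(1-\gamma/2)\Phi$-good map.

Any map is $\Phi$-good for some $\Phi$. Iterating, we obtain a Cauchy sequence of maps whose roughness tends to $0$. Its limit $f$ satisfies $S_1(f)=0$, so $f(xa)=f(x)$ for all $x\in G$ and all letters $a$. Thus $f$ is constant, and its value is fixed by $H$.
\end{proof}

\appendix
\section{Intersections with block languages}\label{app}

We prove Proposition \ref{balanced}. It is a counting version of the fact, used in \cite{dgp} and \cite{orlef}, that a random set of relators meets the languages of all large b-automata. We need it for small languages as well, so we group languages by the amount of data needed to describe them.

\begin{proof}[Proof of Proposition \ref{balanced}]
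It suffices to treat $h=\lfloor d'L\rfloor$. Put $N=\lfloor(2n-1)^{dL}\rfloor$ and $\mu=\frac12N(2n-1)^{-h}$. Then $\mu$ grows exponentially with $L$.

Fix an $h$-frame and a reduced word $s_0$ of length $b_2-b_1$. Given $s=s_0$, the blocks $u,u'$ of $w$ are independent and uniform on certain sets $T,T'$. The subwords $us$ and $su'$ are uniform reduced words of length at most $h$. Hence
\[N\,\P(s=s_0)\geq\mu\max(|T|,|T'|).\]
Consider the language $\mathcal L$ given by sets $A\subset T$ and $B\subset T'$. With $\alpha=|A|/|T|$ and $\beta=|B|/|T'|$, we have
\[\P(w\in\mathcal L)=\P(s=s_0)\big(\alpha(1-\beta)+\beta(1-\alpha)\big).\]
The second factor is at least $\min(\alpha,1-\alpha)$ and at least $\min(\beta,1-\beta)$. If both minima vanish, it equals $0$ or $1$. Put
\[j=\max\big(1,\ \min(|A|,|T\setminus A|),\ \min(|B|,|T'\setminus B|)\big).\]
Then either $\mathcal L$ is empty, and there is nothing to prove, or $N\,\P(w\in\mathcal L)\geq\mu j$.

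The number of entries of $R$ in $\mathcal L$ is binomial with mean $N\,\P(w\in\mathcal L)$. By Chernoff's inequality, it differs from its mean by more than $\frac1L$ times the mean with probability at most $2\exp(-\mu j/(3L^2))$.

The number of choices of the frame, $s_0$, $A$ and $B$ with a given value of $j$ is at most
\[(L+1)^4\,(2n)^L\cdot4\left((2n)^L+1\right)^{2j}\leq e^{KLj},\]
where $K$ depends only on $n$. Therefore $R$ fails to be $h$-balanced with probability at most
\[\sum_{j\geq1}2\exp\left(-j\left(\frac{\mu}{3L^2}-KL\right)\right),\]
which tends to $0$ as $L\to\infty$.
\end{proof}

\end{document}
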